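\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cores}{\mathrm{cor}}
\newcommand{\Div}{\mathrm{Div}}

\begin{document}

\title{A bound for higher class numbers in abelian extensions of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textsc{Abstract -} \begin{small}Let $F$ be a number field contained in an abelian extension of an imaginary quadratic field, for instance a complex cubic field. We prove that the torsion subgroup of $K_n(\OO_F)$ has order at most $\exp(Cn^3)$, with $C$ depending only on $F$. This is the type of growth in $n$ conjectured by Soul\'e, whereas the bounds in the literature are doubly exponential. No prime is excluded. The proof shows that the even $K$-groups are essentially generated by products of elliptic units with elliptic Soul\'e elements, and that these products are values of an Eisenstein modular symbol for a Bianchi group.\\

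\noindent 2020 Mathematics Subject Classification: Primary 19F27, Secondary 11R70, 11G16, 11F75\end{small}

\section{General setting and statement of the main result}\label{intro}

For a number field $F$ and an integer $m\geq2$, let $h_{F,m}$ be the order of the finite group $K_{2m-2}(\OO_F)$. Up to a power of $2$, this is the higher class number which appears in the Lichtenbaum conjecture
$$\zeta_F(1-m)^*=\pm\frac{h_{F,m}}{w_{F,m}}R_{F,m}.$$
Brauer-Kuroda formulas, such as Caputo's formula for dihedral extensions \cite{Ca}, control certain quotients of higher class numbers. The size of a single $h_{F,m}$ is much less understood. The ordinary class number is bounded by a power of the discriminant $D_F$, and Soul\'e (\cite{So3}, Section 5.1) conjectured that
\begin{equation}\label{soule}
|K_n(\OO_F)_{\mathrm{tors}}|\leq\alpha\exp(\beta n^\gamma\log|D_F|)
\end{equation}
for all $n$ and all $F$ of a given degree $d\geq 2$, with $\alpha,\beta$ depending on $d$ and $\gamma$ absolute.

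If $F$ is totally real and $m$ is even there is no regulator, and Wiles' main conjecture gives a bound of this shape for the odd part of $h_{F,m}$. In the other cases even the Lichtenbaum conjecture gives no bound, unless one knows that $R_{F,m}$ is not too small. The available estimates come from reduction theory for $GL_N(\OO_F)$ with $N$ growing with $n$ (see \cite{So2}, \cite{So3}, \cite{BEH}, \cite{Em}, \cite{dT}). They leave out the small primes and are doubly exponential in $n$. The most recent one \cite{dT} applies to totally real and CM fields and, for fixed $F$, reads $\exp(\exp(O(n^2\log n)))$. Our main result is the following.

\begin{teo}\label{main}
Let $F$ be a number field contained in an abelian extension of an imaginary quadratic field $K$. There is a constant $C$, depending only on $F$, such that
$$|K_n(\OO_F)_{\mathrm{tors}}|\leq\exp(Cn^3)\qquad\textrm{for all }n\geq1.$$
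\end{teo}

This covers all abelian fields, all complex cubic fields, and all dihedral extensions of $\Q$ which are cyclic over an imaginary quadratic field. For these fields it gives the dependence on $n$ predicted by (\ref{soule}), with $\gamma=3$. It is not the whole conjecture: we do not prove that $C=O(\log|D_F|)$, and the method needs complex multiplication.

As in \cite{So2}, there is a consequence in the direction of Vandiver's conjecture. Let $\omega$ be the Teichm\"uller character.

\begin{cor}\label{vandiver}
For $F$ as above there is $c>0$ such that, for every prime $p$ unramified in $F$, the $\omega^{1-m}$-eigenspace of the $p$-class group of $F(\mu_p)$ is trivial for $2\leq m\leq c(\log p)^{1/3}$.
\end{cor}
\begin{proof}
For $c$ small, $p\nmid h_{F,m}$ and $\omega^{1-m}\neq1$ in this range. The primes above $p$ are totally ramified in $F(\mu_p)/F$, so inverting them does not change the eigenspace. By Kummer theory, its quotient modulo $p$ therefore embeds in $H^2(\OO_F[\frac1p],\Z/p(m))=K_{2m-2}(\OO_F)/p=0$.
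\end{proof}

We now introduce the objects used in the proof. Set $\OO=\OO_K$ and let $K(\mathfrak n)$ be the ray class field modulo $\mathfrak n$. Choose a positive multiple $f_0$ of $12D_K$ such that $F\subseteq K(f_0)$, the primes dividing $f_0$ generate the class group of $K$, and some character of $\Gal(K(f_0)/K)$ is ramified at all of these primes. Let $f$ be a power of $f_0$, to be fixed in Lemma \ref{bad} in terms of $F$ only, and set
$$L=K(f),\qquad G=\Gal(L/K).$$
There is an elliptic curve $E/L$ with complex multiplication by $\OO$ such that $L(E[\mathfrak nf])=K(\mathfrak nf)$ for all $\mathfrak n$ (\cite{Ka}, 15.3). It has good reduction outside $f$. The group $\Gal(K(\mathfrak nf)/L)$ acts on $E[\mathfrak nf]$ as the group of units of $\OO/\mathfrak nf$ congruent to $1$ modulo $f$, and $K(\mathfrak nf)$ is the field of moduli over $K$ of $E$ together with a generator of $E[\mathfrak nf]$.

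Fix an integer $b_0>1$ prime to $f_0$. Fix also two prime elements of $\OO$, congruent to $1$ modulo $f$, whose norms are distinct rational primes not dividing $b_0$. Given a prime $p$ and an integer $m\geq3$, we use the following notation:
\begin{itemize}
\item $a=m-2$ and $A=H^2(\OO_L[\frac1p],\Z_p(m))$;
\item $\lambda$ is one of the two fixed prime elements, with norm $\ell\neq p$;
\item $b>1$ is an integer prime to $fp\ell$, with $b=b_0$ if $p\mid f$;
\item $q=1$ if $p\nmid f$ and $p>2m+12$, and $q=p^{1+v_p(f)}$ otherwise.
\end{itemize}
The letter $C$ denotes positive integers, possibly different at each occurrence, which depend only on $F$ and not on $p$ or $m$.

Let $\theta$ be the canonical function on $E$ with divisor $b^2(0)-E[b]$. It is compatible with norms along isogenies of degree prime to $b$ (\cite{Ka}, Proposition 1.3). Let $T$ be the $p$-adic Tate module of $E$. Choosing a basis of $T$ over $\OO\otimes\Z_p$, we view the norm as a Galois equivariant quadratic form $\NN:T\to\Z_p(1)$.

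Call a torsion point $z$ \emph{admissible} if $fz$ has order prime to $p$. Taking $p$-primary components then identifies $T_z=\varprojlim_k\{w\mid p^kw=z\}$ with a coset of $T$ in $f^{-1}T$. If moreover $bz\neq0$, the Kummer classes of the $\theta(w)$ define a class $\Theta(z)$ in $H^1(L(z),\Z_p[[T_z]](1))$. We set
$$u(z)=\int_{T_z}d\Theta(z),\qquad c(z)=\int_{T_z}\NN(ft)^{a}\,d\Theta(z)\in H^1(L(z),\Z_p(m-1)).$$
Thus $u(z)$ is the Kummer class of $\theta(z)$, and $c(z)$ is an elliptic Soul\'e element \cite{So1}. Let $J$ be the $\Z_p$-submodule of $\HH^2(L,\Z_p(m))$ (see the notation below) generated by the products
\begin{equation}\label{products}
\cores_{K(f\nu)/L}\big(u(x_1+y_1)\cup c(x_2+y_2)\big).
\end{equation}
Here $x_1,x_2$ are nonzero points of $E[f]$ and $y_1,y_2$ are generators of $E[\nu]$, where $\nu=\lambda^n\pi$, $n\geq0$, and $\pi\equiv1\bmod f$ is a prime element of $\OO$ prime to $pb\ell$.

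The theorem is a consequence of the next two results. The first says that $J$ is small and is proved in Section \ref{symbols}. The second says that $J$ is large and is proved in Sections \ref{modp} and \ref{residues}.

\begin{prop}\label{upper}
There is a positive integer $t_m\leq\exp(Cm^3)$, independent of $p$, such that the order of $q^{Cm}J$ divides $t_m$.
\end{prop}

\begin{prop}\label{lower}
The index of $A\cap J$ in $A$ is at most $q^{Cpm}$. In particular $A\subseteq J$ if $p\nmid f$ and $p>2m+12$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Since $L$ is totally imaginary, $A$ is the $p$-part of $K_{2m-2}(\OO_L)$ for every $p$ (\cite{We}, VI.8). Its $p$-rank is at most $Cp$, as recalled below. The two propositions therefore give $|A|\leq p^{v_p(t_m)}q^{Cpm}$. Multiplying over all $p$, we get
$$\log h_{L,m}\leq\log t_m+Cm\sum_{p}p\log q\leq Cm^3.$$
The kernel of $K_{2m-2}(\OO_F)\to K_{2m-2}(\OO_L)$ is killed by $[L:F]$, and for each fixed $p$ the $p$-rank of $K_{2m-2}(\OO_F)$ is bounded independently of $m$. Hence $\log h_{F,m}\leq Cm^3$. Finally, the torsion of $K_{2m-1}(\OO_F)$ is known explicitly and has order at most $C^m$ (see \cite{We}, VI.8 and VI.9, for the last two facts about $K$-groups).
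\end{proof}

The link between cup products of special units and modular symbols is due to Busuioc \cite{Bu} and Sharifi \cite{Sh}. Our construction by residues, and the computation of the Hecke operator, follow the method of Sharifi and Venkatesh \cite{SV}, with the elliptic polylogarithm (\cite{BL}, \cite{Ki}) in place of units. Versions for $K_2$ and Bianchi groups are in \cite{Go} and \cite{LSSW}. Bounding torsion by a determinant is Gabber's idea, as in \cite{So2}. The gain here is that the arithmetic group is fixed and only the coefficients vary with $m$. In Section \ref{modp} we adapt Sinnott's proof of Washington's theorem \cite{Si} (compare \cite{La}), and in Section \ref{residues} we use Kolyvagin's derivative operator (see \cite{Ru}).\\

\emph{Notation and standard results}
\begin{itemize}
\item For a smooth $L$-variety $Y$, we write $\HH^i(Y,-)$ for the direct limit, over finite sets $\Sigma\ni p$ of rational primes, of the $p$-adic \'etale cohomology of a model of $Y$ over $\OO_L[1/\Sigma]$. Purity, localization sequences and Leray spectral sequences hold for large $\Sigma$ and pass to the limit. In particular there is an exact sequence
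\begin{equation}\label{loc}
0\to A\to\HH^2(L,\Z_p(m))\stackrel{\partial}{\to}\bigoplus_{v\nmid p}H^1(k_v,\Z_p(m-1)).
\end{equation}
\item For $i=1,2$ and all $j,k$, the group $H^i(\OO_L[\frac1p],\Z/p^k(j))$ has $p$-rank at most $Cp$. Indeed, by Kummer theory this rank is bounded by the $p$-rank of the class group of $L(\mu_p)$ plus $Cp$, and that class group has order at most $p^{Cp}$ by Minkowski's bound.
\item For the distribution relations and integrality of the $\theta(z)$, and for Kronecker's limit formula, we refer to \cite{dS}, II.2 and II.5.
\end{itemize}

\section{Products of elliptic elements and modular symbols}\label{symbols}

In this section we prove Proposition \ref{upper}. Let $W$ be the completion of $\OO$ at a prime above $p$. For an abelian variety $B$ with an action of $\OO$, let $T^+B$ and $T^-B$ be the tensor products of $T_pB$ with $W$ over $\OO\otimes\Z_p$, along the inclusion $\OO\to W$ and along its conjugate. We write $\psi=T^+E$ and $\bar\psi=T^-E$, so that $\psi\bar\psi=W(1)$.

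For $k\leq2m+12$, let $R_k(B)$ be the symmetric algebra of $q^{-1}(T^+B\oplus T^-B)$ modulo terms of degree greater than $k$. By the choice of $q$, we have $\exp(t)\in R_k(B)$ for $t\in f^{-1}T_pB$. Let $\LL_k$ be the lisse sheaf on $B$ obtained from $\varprojlim_j[p^j]_*\Z/p^j$ by extending scalars along $\exp:\Z_p[[T_pB]]\to R_k(B)$. We call $k$ its \emph{level}. The map $t\mapsto\exp(t)$ on $T_z$ identifies the stalk at an admissible point $z$ with $R_k(B)$. An $\OO$-linear homomorphism $g$ induces $\LL_k\to g^*\LL_k$, given on these stalks by $R_k(g)$. It is an isomorphism if $g$ is an isogeny of degree prime to $p$.

\begin{lemma}\label{vanishing}
There is an absolute constant $e$ such that, with $Q=q^e$, the following holds for $d=\dim B\leq2$ and any twist of $\LL_k$ by a character $\psi^s\bar\psi^t$. The projection $\HH^i(B,\LL_k)\to\HH^i(B,\LL_{k-4})$ is killed by $Q$ if $i<2d$. If $d=1$ and $i=2$, the same is true on the classes whose image under the augmentation $\LL_k\to W$ has degree zero.
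\end{lemma}
\begin{proof}
The geometric cohomology of $\LL_k$ is computed by the Koszul complex of $R_k(B)$ on the elements $\exp(t_j)-1$, for a basis $(t_j)$ of $T_pB$. Each of them is $t_j$ times a unit, and the $t_j$ span a lattice containing $q^2$ times every linear form. Up to a bounded power of $q$, we may thus use the Koszul complex on a system of coordinates. Its cohomology is concentrated in polynomial degree $k$ for $i<2d$, and is $W$, in polynomial degree $0$, for $i=2d$. So lowering the level by one kills the relevant geometric classes up to a bounded power of $q$. The Leray filtration has at most four relevant steps.
\end{proof}

Set $X=E\times E$, with its action of $M_2(\OO)$. Then $R_k(X)$ is a quotient of $R=W[u_1,u_2,\bar u_1,\bar u_2]$. Galois acts on $u_i$ through $\psi$ and on $\bar u_i$ through $\bar\psi$. A matrix $g$ acts on $(u_1,u_2)$ as on the standard basis of $\OO^2$, and on $(\bar u_1,\bar u_2)$ through $\bar g$. Multiplication by $u_i$ is a map $\LL_k\to\LL_k\otimes\psi^{-1}$, and similarly for $\bar u_i$.

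A line $\xi\in\PP^1(K)$ determines an elliptic curve $Z_\xi\subset X$. Let $u_\xi$ and $\bar u_\xi$ be generators of $q^{-1}T^+Z_\xi$ and $q^{-1}T^-Z_\xi$. They are primitive linear forms in $u_1,u_2$ and in $\bar u_1,\bar u_2$ respectively. Since $u_\xi$ has augmentation zero, Lemma \ref{vanishing} and the localization sequence give a class
$$P^+_\xi\in\HH^1(Z_\xi\smallsetminus0,\ \LL_{2m+8}\otimes\psi^{-1}(1))$$
with residue $Qu_\xi$ at the origin. The class $QP_\xi^+$ is determined by its residue at level $2m+4$. We define $P^-_\xi$ in the same way from $\bar u_\xi$.

\begin{lemma}\label{sigma}
For $\xi\neq\xi'$ there are classes $\sigma^\pm(\xi,\xi')$ of degree $2$ on $X\smallsetminus(Z_\xi\cup Z_{\xi'})$, with coefficients in $\LL_{2m}\otimes\psi^{-2}(2)$ and $\LL_{2m}\otimes\bar\psi^{-2}(2)$ respectively. They are antisymmetric, linear in each of the chosen generators, and satisfy:
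\begin{itemize}
\item[(i)] $\bar u_\xi\bar u_{\xi'}\sigma^+(\xi,\xi')=u_\xi u_{\xi'}\sigma^-(\xi,\xi')$;
\item[(ii)] $u_{\xi''}\sigma^+(\xi,\xi')+u_\xi\sigma^+(\xi',\xi'')=u_{\xi'}\sigma^+(\xi,\xi'')$ outside the three curves;
\item[(iii)] if $g\in M_2(\OO)$ has determinant prime to $p$, the trace of $\sigma^+(\xi,\xi')$ along $g$ is $\sigma^+(g\xi,g\xi')$, formed with the generators $gu_\xi$, $gu_{\xi'}$;
\item[(iv)] for the coordinate axes $\xi_1,\xi_2$, we have $\sigma^+(\xi_1,\xi_2)=\pm Q^2P^+_{\xi_1}\boxtimes P^+_{\xi_2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Z$ be a finite union of curves $Z_\xi$. By purity, a class of degree $3$ on $X$ with support in $Z$ is the same as a family of classes of degree $1$ on the components, with the intersection points removed, whose residues add up to zero at each of these points. The pair $(u_{\xi'}P^+_\xi,\,-u_\xi P^+_{\xi'})$ is such a family. By Lemma \ref{vanishing}, $Q$ times this pair is the residue of a class $\tilde\sigma$ of level $2m+4$ on the complement. Let $\sigma^+(\xi,\xi')$ be the image of $Q^2\tilde\sigma$ at level $2m$, and define $\sigma^-$ likewise.

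Write any of the asserted identities for the classes $Q\tilde\sigma$. The two sides have the same residues along the curves. For (ii) and (iv) this is immediate. For (i) and (iii) it follows from the equalities $Q\bar u_\xi P^+_\xi=Qu_\xi P^-_\xi$ and $Qg_*P^+_\xi=QP^+_{g\xi}$ at level $2m+4$, whose two sides have the same residue at the origin. The difference therefore comes from $\HH^2(X,-)$, and $Q$ times it vanishes at level $2m$. Independence of the choices, antisymmetry and linearity follow in the same way.
\end{proof}

Let $V$ be the $\OO$-module of polynomials of bidegree $(a,a)$ in $(u_1,u_2)$ and $(\bar u_1,\bar u_2)$, and set $H=\HH^2(L,W(m))$. Let $y$ be an admissible closed point of $X$ outside $Z_\xi\cup Z_{\xi'}$. Pull $\sigma^+(\xi,\xi')$ back to $y$, take the part of bidegree $(a+2,a)$ and corestrict to $L$. The result is a polynomial with coefficients in $H$, because $\psi^a\bar\psi^a(2)=W(m)$.

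A primitive linear form is a coordinate, so it acts injectively on polynomials with coefficients in any $W$-module. Hence (i) shows that our polynomial is uniquely of the form
$$u_\xi u_{\xi'}\,S(\xi,\xi';y),\qquad S(\xi,\xi';y)\in V\otimes_\OO H.$$
The element $S$ does not depend on the chosen generators. We extend it additively to zero-cycles $Y$. By (ii) and (iii),
\begin{equation}\label{rules}
\begin{gathered}
S(\xi,\xi';Y)+S(\xi',\xi'';Y)=S(\xi,\xi'';Y),\\
S(g\xi,g\xi';Y)=g\,S(\xi,\xi';g^{-1}Y).
\end{gathered}
\end{equation}

Let $\Gamma$ be the group of matrices in $GL_2(\OO)$ congruent to $1$ modulo $f$. It is a torsion-free subgroup of $SL_2(\OO)$, and the stabilizer of each line is a lattice in a unipotent group. By a \emph{symbol} with values in an $\OO$-module $H'$ we mean a $\Gamma$-homomorphism $\Phi:\Div^0(\PP^1(K))\to V\otimes_\OO H'$.

The matrices $g\equiv1\bmod f$ of determinant $\lambda$ form $\ell+1$ cosets $\Gamma g$. The kernels of these $g$ on $X$ are the $\ell+1$ lines of $X[\lambda]\cong\F_\ell^2$. The Hecke operator is
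$$(T_\lambda\Phi)(D)=\sum_g(\lambda g^{-1})\,\Phi(gD),$$
where the scalar matrix $\lambda$ acts on $V$ as $\ell^a$.

Fix $x=(x_1,x_2)\in X[f]$ with $x_1,x_2\neq0$, and let $\PP_x$ be the set of lines $\xi$ with $x\notin Z_\xi$. It contains $\xi_1$ and $\xi_2$. If $\xi\in\PP_x$ and $y$ has order prime to $f$, then $x+y\notin Z_\xi$. In particular $\PP_x$ is stable under the matrices congruent to $1$ modulo $f$.

\begin{lemma}\label{symbol}
There is a symbol $S_x$ with values in $H$ such that
$$S_x((\xi)-(\xi'))=S(\xi,\xi';x)\quad\textrm{for }\xi,\xi'\in\PP_x.$$
On $\Div^0(\PP_x)$ we have $T_\lambda S_x=(1+\ell^{a+1})S_x$.
\end{lemma}
\begin{proof}
By (\ref{rules}), the formula defines a $\Gamma$-homomorphism on $\Div^0(\PP_x)$. There is an equality of zero-cycles
$$\sum_gg^{-1}(x)=\sum_g(x+\ker g)=\lambda^{-1}(x)+\ell\,(x).$$
Applying (\ref{rules}) gives $\sum_gg^{-1}S_x(gD)=(\ell^{-a}+\ell)S_x(D)$, which is the last claim.

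It remains to extend $S_x$. Take a representative $\xi$ of a $\Gamma$-orbit outside $\PP_x$, with stabilizer $U$. Let $t$ be the pull-back to $X$ of a rational function on $X/Z_\xi$ with a simple zero at the origin. It is fixed by $U$. Let $\sigma$ be a class defined outside $Z_\xi$ and finitely many $Z_{\xi'}$ with $\xi'\in\PP_x$. We define its value at $x$ by taking the residue of $[t]\cup\sigma$ along $Z_\xi$ and pulling it back to $x$, where $[t]$ is the Kummer class.

This operation is $R$-linear and $U$-equivariant, and it is the usual pull-back when $\sigma$ extends across $Z_\xi$. So Lemma \ref{sigma} gives elements $S(\xi,\xi';x)$, for $\xi'\in\PP_x$, which satisfy (\ref{rules}) for $\xi''\in\PP_x$ and $g\in U$. The formula
$$S_x((\gamma\xi)-(\xi'))=\gamma\,S(\xi,\gamma^{-1}\xi';x),\qquad\gamma\in\Gamma,$$
is then well defined and gives the required extension.
\end{proof}

Let $\MM_x$ be the $\OO$-module representing the symbols $\Phi$ which satisfy $T_\lambda\Phi=(1+\ell^{a+1})\Phi$ on $\Div^0(\PP_x)$. It is a quotient of $(\Div^0(\PP^1(K))\otimes V^\vee)_\Gamma$, and we regard $S_x$ as a homomorphism $\MM_x\to H$. A \emph{boundary symbol} is one of the form $(\xi)-(\xi')\mapsto B(\xi)-B(\xi')$, with $B$ a $\Gamma$-equivariant function on $\PP^1(K)$.

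\begin{lemma}\label{torsion}
The torsion subgroup of $\MM_x$ has order at most $\exp(Cm^3)$. Every $\OO$-linear map $\MM_x\to\C$ is a boundary symbol.
\end{lemma}
\begin{proof}
The group $\Gamma$ is finitely presented and has finitely many orbits on $\PP^1(K)$, with finitely generated stabilizers. Hence the $\Z[\Gamma]$-module $\Div^0(\PP^1(K))$ is finitely presented and $\Div^0(\PP_x)$ is finitely generated. Fix presentations and generators once and for all. The rank of $V$ is $(m-1)^2$, and a fixed matrix acts on $V$ with entries of size at most $C^m$. So $\MM_x$ is the cokernel of an integer matrix with at most $Cm^2$ rows and columns and entries of size at most $C^m$. The order of its torsion divides a nonzero minor of maximal size, and Hadamard's inequality gives the first claim.

Let $\Phi:\MM_x\to\C$ be $\OO$-linear. The class in $H^1(\Gamma,V\otimes\C)$ of the cocycle $\gamma\mapsto\Phi((\gamma\xi)-(\xi))$ does not depend on $\xi$. So it is trivial on the stabilizer of every cusp. Taking $\xi\in\PP_x$, we see that $T_\lambda$ multiplies it by $1+\ell^{a+1}$.

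A class which is trivial at the cusps is represented by compactly supported closed forms on the hyperbolic manifold attached to $\Gamma$. Give the local system its $SL_2(\C)$-invariant bundle metric. The infimum of the $L^2$-norms of these representatives is a norm on the space of such classes, by Poincar\'e duality. Each matrix $\lambda g^{-1}$ acts on $V\otimes\C$ as $\ell^{a/2}$ times an element of $SL_2(\C)$. Hence $T_\lambda$ has norm at most $(\ell+1)\ell^{a/2}$. Since $a\geq1$,
$$1+\ell^{a+1}-(\ell+1)\ell^{a/2}=(\ell^{a/2}-1)(\ell^{a/2+1}-1)>0.$$
So the class of $\Phi$ is zero, which means that $\Phi$ is a boundary symbol.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $\varphi\in V^\vee$ be the coefficient of $u_2^a\bar u_2^a$. Put $D=(\xi_1)-(\xi_2)$ and $s(Y)=\varphi(S(\xi_1,\xi_2;Y))$. Take $x$, $\nu$ and $y=(y_1,y_2)$ as in (\ref{products}). We claim that
\begin{equation}\label{claim}
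s(x+y)\in S_x((\MM_x)_{\mathrm{tors}}).
\end{equation}

Write $y_2=-ty_1$ with $t\in f\OO$. For a divisor $\delta=\lambda^i\pi^j$ of $\nu$, set
$$g_\delta=\begin{pmatrix}\delta&0\\t&1\end{pmatrix}.$$
The closed point $x+y$ is the cycle $x+(\OO/\nu)^\times y=\sum_\delta\mu(\nu/\delta)\,g_\delta^{-1}(x)$, where $\mu$ is the M\"obius function. By (\ref{rules}), $s(x+y)$ is the image under $S_x$ of
\begin{equation}\label{element}
\sum_\delta\mu(\nu/\delta)\ g_\delta D\otimes(\varphi\circ g_\delta^{-1}),
\end{equation}
whose denominators are prime to $p$.

Let $B$ be a $\Gamma$-equivariant function with values in $V\otimes\C$. Then $B(\xi)$ is fixed by a unipotent lattice, so it is a multiple of $u_\xi^a\bar u_\xi^a$. Thus $g_\delta^{-1}B(g_\delta\xi_1)$ is a multiple of $u_1^a\bar u_1^a$ and is killed by $\varphi$. Moreover $g_\delta^{-1}B(g_\delta\xi_2)=B(\xi_2)$, since $g_\delta$ fixes the second basis vector. As $\sum_\delta\mu(\nu/\delta)=0$, every boundary symbol kills (\ref{element}). By Lemma \ref{torsion} this element is torsion, which proves (\ref{claim}).

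We now compare $s$ with the products (\ref{products}). The Kummer classes of $\theta$ give a class $\Theta\in\HH^1(E\smallsetminus E[b],\LL_{2m+8}(1))$ with residue $b^2(0)-E[b]$. At an admissible point $z$, its part of degree $0$ is $u(z)$. Its part of bidegree $(a,a)$ is $\epsilon\,c(z)$, where $\epsilon=(q/f)^{2a}/a!^2$ divides $q^{2a}$ in $\Z_p$.

Identify $Z_{\xi_i}$ with $E$, and $[b]^*\LL$ with $\LL$. The residue of $[b]^*P^+_{\xi_i}$ at each point of $E[b]$ is then $b^{-1}Qu_i$. Comparing residues and using Lemma \ref{vanishing}, we get
$$Q^2u_i\Theta=Q\big(b^2P^+_{\xi_i}-b\,[b]^*P^+_{\xi_i}\big)$$
at level $2m$. Multiply these two identities ($i=1,2$), evaluate at $z=x+y$ and use Lemma \ref{sigma} (iv). We find that $Q^4\epsilon$ times the product (\ref{products}) is a $\Z_p$-linear combination of the four elements $s(b^iz_1,b^jz_2)$, $i,j\in\{0,1\}$. The claim (\ref{claim}) applies to each of them.

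Therefore $q^{Cm}J\subseteq\sum_xS_x((\MM_x)_{\mathrm{tors}})$. We take for $t_m$ the product of the orders of the groups $(\MM_x)_{\mathrm{tors}}$, over all $x$ and both choices of $\lambda$.
\end{proof}

\section{Elliptic elements modulo $p$}\label{modp}

The elements $u(z)$ and $c(z)$ of level $f$ might be very divisible by $p$. In this section we show that this does not happen at a suitable auxiliary level. Set $L_n=K(f\lambda^n)$ and $\GG_n=\Gal(L_n/K)$. Fix generators $x_0$ of $E[f]$ and $y_n$ of $E[\lambda^n]$, and put $z_n=x_0+y_n$. For $n\geq2$, the group $\Gal(L_n/L_{n-1})$ acts on $z_n$ by the translations by $E[\lambda]$. We use the idempotent
$$e_n=1-\frac1\ell\sum_{g\in\Gal(L_n/L_{n-1})}g.$$
When $p\nmid f$, we fix a prime of $\overline\Q$ above $p$. We denote by $\pp$ the prime of $K$ below it and by a bar the reduction of curves and points.

\begin{lemma}\label{units}
Suppose that $p\nmid f$. For all large $n$, the map $e_n\F_p[\GG_n]\to L_n^\times/p$, $r\mapsto r\,\theta(z_n)$, is injective.
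\end{lemma}
\begin{proof}
Let $\phi$ be the Frobenius of $\pp$. For $w\in L_n^\times$ a unit at the chosen prime, set
$$\Lambda(w)=\frac1p\Big(\frac{\phi(w)}{w^{N\pp}}-1\Big)\in\overline\F_p.$$
This is a homomorphism. On torsion points of order prime to $p$, $\phi$ is induced by an isogeny $\varpi:E\to E^\phi$ which lifts Frobenius and acts on invariant differentials as $p$ times a unit (\cite{dS}, II.1). Hence $\Lambda(\theta(z))=\mathcal R(\bar z)$, where $\mathcal R$ is the reduction of the function $p^{-1}((\theta^\phi\circ\varpi)\,\theta^{-N\pp}-1)$. This rational function on $\bar E$ is regular outside $\bar E[b]$, and
$$d\mathcal R=\frac1p\,\varpi^*d\log\theta^\phi-\frac{N\pp}{p}\,d\log\theta.$$
The first term has poles of order $N\pp>1$ and the second has at most simple poles. So $\mathcal R$ has a pole. The same construction applies to every conjugate of $E$.

Write $\varprojlim\GG_n=\Delta\times\Z_\ell$ with $\Delta$ finite. Let $k_0=\F_p(\mu_\ell,\mu_{|\Delta|})$ and let $\ell^j$ be the number of $\ell$-power roots of unity in $k_0$. Suppose that the kernel is nonzero for infinitely many $n$. It is an ideal, so over $\overline\F_p$ it contains $\sum_g\rho(g)g$ for some homomorphism $\rho:\GG_n\to\overline\F_p^\times$ which is nontrivial on $\Gal(L_n/L_{n-1})$.

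Take the trace of the coefficients down to $k_0$. Only the $g$ with $\rho(g)\in k_0$ survive. For large $n$ they form the product of $\Delta$ with the group acting on $z_n$ by translations by $E[\lambda^j]$. We may also multiply by the Galois elements sending $y_n$ into $y_n+E[\lambda^{n-j}]$. We obtain
\begin{equation}\label{sinnott}
\sum_{\delta\in\Delta}\ \sum_{s\in E[\lambda^j]}\rho(\delta)\,\varepsilon(s)\,\Lambda\big(\delta\theta(x_0+s+y)\big)=0\quad\textrm{for all }y\in y_n+E[\lambda^{n-j}],
\end{equation}
where $\varepsilon$ takes values in $k_0^\times$. After passing to a subsequence, $\rho|_\Delta$ and $\varepsilon$ do not depend on $n$.

Let $B$ be the Zariski closure of the image of the homomorphism
$$E[\lambda^\infty]\to\prod_{\delta\in\Delta}\bar E^\delta,\qquad y\mapsto(\overline{\delta y})_\delta.$$
It is an abelian variety, and each projection $\mathrm{pr}_\delta$ is surjective on it. The left-hand side of (\ref{sinnott}) is the value of a rational function $\sum_\delta\mathrm{pr}_\delta^*\mathcal R_\delta$ on $B$. Consider the closure of the images of the cosets in (\ref{sinnott}) with $n\geq n_0$. It is independent of $n_0$ for $n_0$ large, hence stable under translation by $E[\lambda^\infty]$, hence equal to $B$. So the rational function is zero.

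Let $B_\delta$ be the reduced identity component of the kernel of $\mathrm{pr}_\delta$ on $B$. The poles of $\mathrm{pr}_\delta^*\mathcal R_\delta$ are translates of $B_\delta$. Therefore the sum of the terms with $B_\delta=B_1$ has no pole.

If $B_\delta=B_1$, there is a quasi-isogeny $\alpha:\bar E\to\bar E^\delta$ which agrees with $\delta$ on the $\lambda$-adic Tate module. An element of $\mathrm{End}(\bar E)\otimes\Q$ preserving this line lies in $K$: such elements form a subalgebra containing $K$, and a quaternion algebra preserves no line. Since $E$ and $E^\delta$ are $\OO$-linearly isogenous, $\alpha$ lifts to an $\OO$-linear quasi-isogeny $E\to E^\delta$. If $\delta$ has order $h$, the composite $\alpha^{\delta^{h-1}}\circ\cdots\circ\alpha^\delta\circ\alpha$ acts trivially on the $\lambda$-adic Tate module, so it is $1$. The fractional ideal describing the kernel of $\alpha$ thus has trivial $h$-th power, and $\alpha$ is an isomorphism.

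It follows that $\delta\theta(x_0+y)=\theta(x_\delta+y)$ for $y\in E[\lambda^\infty]$, with $x_\delta=\alpha^{-1}\delta x_0\in E[f]$. The points $x_\delta$ are distinct, because $L_n$ is the field of moduli of $(E,z_n)$. The sum of the terms with $B_\delta=B_1$ is therefore the pull-back under $\mathrm{pr}_1$ of
$$w\mapsto\sum_{B_\delta=B_1}\ \sum_s\rho(\delta)\,\varepsilon(s)\,\mathcal R(\bar x_\delta+\bar s+w).$$
The points $\bar x_\delta+\bar s$ are distinct modulo $\bar E[b]$, so this function has a pole. This is a contradiction.
\end{proof}

\begin{lemma}\label{soul}
Suppose that $p\nmid f$. For all large $n$, the class $e_nc(z_n)$ is nonzero in $H^1(L_n,\Z/p(m-1))$.
\end{lemma}
\begin{proof}
For $z$ of order prime to $p$, let $z'$ be the point of order prime to $p$ with $pz'=z$. Modulo $p$ and up to a unit,
$$c(z)=\sum_{t\in E[p]}[\theta(z'+t)]\otimes\NN(t)^a.$$

If $p-1$ divides $a$, this is the product of the $\theta(z'+t)$ over the generators $t$ of $E[p]$. By the distribution relation it equals $\prod_{\pp\mid p}(1-\mathrm{Frob}_\pp^{-1})\,\theta(z)$. Each $\mathrm{Frob}_\pp$ has infinite order in $\varprojlim\GG_n$, so this factor is invertible in $e_n\F_p[\GG_n]$ for large $n$. We conclude by Lemma \ref{units}.

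Otherwise $\zeta\in(\OO/\pp)^\times$ multiplies $\NN(t)^a$ by $\zeta^{-i}$, for some $1\leq i\leq N\pp-2$. Work over the ring of integers of the completed maximal unramified extension of $\Q_p$. Choose a parameter $Y$ of the formal group of $E$ on which the $(N\pp-1)$-th roots of unity act linearly. Its value $Y_0$ at a generator $t_0$ of $E[\pp]$ is a uniformizer of a totally ramified extension of degree $N\pp-1$. A unit of this extension can be written as $g(Y_0)$, where the power series $g$ is well defined modulo $(p,Y^{N\pp-1})$. So the coefficient of $Y^i$ in $Yg'/g$ defines a homomorphism $\Lambda_i$ from the units to $\overline\F_p$.

For an unramified point $w$ with $\bar w\notin\bar E[b]$, we have
$$\Lambda_i(\theta(w+\zeta t_0))=\zeta^i\,\mathcal R_i(\bar w).$$
Here $\mathcal R_i$ is a rational function, regular outside $\bar E[b]$, with a pole of order $i$ at each simple pole of $\theta$. Up to a nonzero constant, $\Lambda_i(c(z))$ is thus the value at $w=\bar z'$ of
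$$\mathcal R_i(w)\quad\textrm{if $p$ is inert,}\qquad\sum_{j=1}^{p-1}j^a\,\mathcal R_i(w+j\bar t_1)\quad\textrm{if $p$ splits,}$$
where in the second case $\bar t_1$ generates $\bar E[p]$. This function has a pole, and all its poles lie in $\bar E[bp]$. So it is not invariant under translation by $\bar E[\lambda]$. For large $n$ it follows that $c(z_n)$ is not fixed by $\Gal(L_n/L_{n-1})$ modulo $p$.
\end{proof}

For the finitely many primes dividing $f$, bounded divisibility is enough.

\begin{lemma}\label{bad}
If $f$ is a sufficiently large power of $f_0$, the following hold.
\begin{itemize}
\item[(i)] The $\Z[G]$-module generated by the $\theta(x_1)$, $0\neq x_1\in E[f]$, contains a free module of rank one.
\item[(ii)] For every $p\mid f$ and $m\geq3$, the restriction of $c(x_0)$ to $L(\mu_{p^\infty})$ is nonzero modulo $p^{v_p(f)}$.
\end{itemize}
\end{lemma}
\begin{proof}
For each character $\chi$ of $G$ there is an ideal $\mathfrak g\neq1$ dividing $f$ such that the $L$-function of $\chi$ modulo $\mathfrak g$ has a simple zero at $0$. If $\chi$ is ramified, take its conductor. If $\chi$ is unramified, take a prime dividing $f$, with $\chi(\mathfrak g)\neq1$ when $\chi\neq1$. By Kronecker's limit formula, $\sum_g\chi(g)\log|g\theta(x_1)|\neq0$ for a generator $x_1$ of $E[\mathfrak g]$. This proves (i).

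Put $s=v_p(f)$. The function $\NN(ft)$ on $T_{x_0}$ is congruent to a constant unit modulo $p^s$. So (ii) says that $\theta(x_0)$ is not a $p^s$-th power in $L(\mu_{p^\infty})$. If it were, it would be a root of unity times a $p^s$-th power in $L$, since $\mu_{2p}\subset L$. The same would hold for its norm in $K(f_0)$. Up to conjugation this norm is the value of $\theta$ at a generator of $E[f_0]$. It does not depend on $f$, and it is not a root of unity by the limit formula and the choice of $f_0$. This is impossible for large $s$.
\end{proof}

Let $M$ be a power of $p$ divisible by $p^{1+v_p(f)}$, and fix a generator of $\mu_M$. For a class $\eta\in H^1(L_n,\Z/M(j))$, let $\FF(\eta)$ be the set of functions
$$\GG_n\to\Z/M,\qquad g\mapsto(g\eta)(\phi),$$
as $\phi$ runs over the absolute Galois group of $L_n(\mu_M)$. This is a group of functions. It is stable under translation, as one sees by conjugating $\phi$. The three lemmas can now be summed up as follows.

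\begin{prop}\label{detect}
There is an integer $n\geq0$ with the following property. Let $\gamma:G\to\Z/M$ be a function such that
$$\sum_{g\in\GG_n}\alpha(g)\beta(g)\gamma(g)=0$$
for all nonzero $x_1\in E[f]$, all $\alpha\in\FF(u(x_1+y_n))$ and all $\beta\in\FF(c(z_n))$. Then $q^C\gamma=0$.
\end{prop}
\begin{proof}
Suppose first that $p\nmid f$, and take $n$ large. The fields $L_n$ and $L(\mu_M)$ are linearly disjoint over $L$. So $\Gal(L_n/L)$ acts trivially on the kernel of the restriction from $L_n$ to $L_n(\mu_M)$, and $e_n$ kills this kernel. Lemmas \ref{units} and \ref{soul} therefore remain true over $L_n(\mu_M)$.

By duality and Nakayama's lemma, the first says that $\FF(u(z_n))$ contains every function in the image of $e_n$. Hence $e_n(\beta\gamma)=0$. As $\gamma$ is invariant under $\Gal(L_n/L)$, this means $(e_n\beta)\gamma=0$. By the second lemma and translation, $e_n\beta$ can be made a unit at any given point. So $\gamma=0$.

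If $p\mid f$, take $n=0$. By Lemma \ref{bad} (i) and Kummer theory, the groups $\FF(u(x_1))$ together generate a group containing $p^r$ times every function, with $r$ independent of $m$ and $M$. Thus $p^r\beta\gamma=0$. By Lemma \ref{bad} (ii) and translation, $p^{r+v_p(f)}\gamma=0$.
\end{proof}

\section{Computations with residues}\label{residues}

In this section we prove Proposition \ref{lower}. Take $n$ as in Proposition \ref{detect}, and take $M$ large enough to kill $A$. Fix a nonzero $x_1\in E[f]$ and write $u=u(x_1+y_n)$, $c=c(z_n)$.

Consider a prime of $K$ of degree one, prime to $fpb\ell$, which splits completely in $L_n(\mu_M)$. It has a generator $\pi\equiv1\bmod f\lambda^n$, whose norm $N$ is congruent to $1$ modulo $M$. For $v\nmid p$, the Bockstein map identifies the $M$-torsion of $H^1(k_v,\Z_p(m-1))$ with $H^0(k_v,\Z/M(m-1))$.

\begin{lemma}\label{kolyvagin}
There are a generator $\zeta$ of $(\OO/\pi)^\times$ and a class $w\in\HH^2(L_n,\Z_p(m))$ with the following properties. First, $M\,\cores_{L_n/L}(w)\in J$. Second, $\partial_vw=0$ for $v\nmid p\pi$. Third, for $v\mid\pi$ the residue $\partial_vw$ is killed by $M$ and equals
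$$\log_\zeta(u\bmod v)\cdot c(\mathrm{Frob}_v)\in\Z/M(m-1).$$
\end{lemma}
\begin{proof}
The extension $L'=K(f\lambda^n\pi)$ of $L_n$ is cyclic of degree $N-1$. It is totally ramified above $\pi$ and unramified elsewhere. Let $\tau$ generate its Galois group and write $\cores$ for $\cores_{L'/L_n}$. Let $y$ generate $E[\pi]$, and put
$$u'=u(x_1+y_n+y),\qquad c'=c(z_n+y).$$
Then $u'$ is a global unit. The norm compatibility of $\theta$ along $\pi$, together with $\NN(\pi t)=N\,\NN(t)$, gives
$$\cores(u')=0,\qquad\cores(c')=(N^{-a}-1)\,c,$$
the first equality holding already in $L_n^\times$. The classes $c$ and $c'$ are unramified outside $p$. At a prime above $\pi$ the point $y$ reduces to zero, so $u'$ and $c'$ have the same reductions as $u$ and $c$.

By Hilbert's Theorem 90, $u'=(\tau-1)\beta$ for some $\beta\in L'^\times$, written additively. Let $\mathcal D=\sum_{i=0}^{N-2}i\tau^i$. Then $\mathcal Du'=(N-1)\beta-\cores(\beta)$. By the projection formula, $\cores(\mathcal Du'\cup c')=(N-1)w_0$, where
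$$w_0=\cores(\beta\cup c')+\frac{1-N^{-a}}{N-1}\,\cores(\beta)\cup c.$$
Set $w=\frac{N-1}{M}w_0$. The corestriction of $Mw$ to $L$ is a sum of products (\ref{products}), which gives the first property.

Since $u'$ is a unit, $\beta$ has the same valuation $j_v$ at all the primes of $L'$ above a prime $v$ of $L_n$. If $v\nmid p\pi$, then
$$\partial_vw_0=j_v(N^{-a}-1)\,c+j_v(1-N^{-a})\,c=0.$$
If $v\mid\pi$, then
$$\partial_vw_0=j_v\Big(1+\frac{1-N^{-a}}{N-1}\Big)c,\qquad\partial_vw=j_v\,N^{-a}\,\frac{N^{m-1}-1}{M}\,c.$$
The group $H^1(k_v,\Z_p(m-1))$ is $\Z_p(m-1)/(N^{m-1}-1)$. So $\partial_vw$ is killed by $M$ and corresponds to $j_v\,c(\mathrm{Frob}_v)$.

Finally $u\equiv\tau\beta/\beta\equiv\zeta^{j_v}$ modulo the prime above $v$, where $\zeta$ is the image of $\tau$ under the tame character. This generator of $k_v^\times=(\OO/\pi)^\times$ does not depend on $v$, because $L'/K$ is abelian.
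\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\Omega\subseteq\HH^2(L,\Z_p(m))$ be generated by the classes $\cores_{L_n/L}(w)$, for all $x_1$ and $\pi$. By (\ref{loc}) and Lemma \ref{kolyvagin}, $M\Omega\subseteq A\cap J$.

Let $\mathcal S$ be the group of classes in $H^1(\OO_L[\frac1p],\Z/M(1-m))$ which are locally trivial above $p$. We have $H^2(\OO_L[\frac1p],\Z/M(m))=A/M=A$. Poitou-Tate duality and local duality (\cite{NSW}, VIII.6) therefore give
\begin{equation}\label{pt}
|A|\leq|\mathcal S|\cdot\prod_{v\mid p}|H^0(L_v,\Z/M(1-m))|\leq|\mathcal S|\,q^{Cm}.
\end{equation}
For the last inequality, note that the cyclotomic character of $L_v$ has image of index at most $[L:\Q]$, and is surjective if $q=1$.

Consider the pairing
$$\Omega\times\mathcal S\to\Z/M,\qquad\langle w,\kappa\rangle=\sum_{v\nmid p}\partial_vw\cdot\kappa(\mathrm{Frob}_v).$$
If $Mw=0$, then $w$ is the Bockstein of a class in $H^1(L,\Z/M(m))$ whose residues are the $\partial_vw$, up to a common sign. The reciprocity law, applied to the cup product of that class with $\kappa$, gives $\langle w,\kappa\rangle=0$. So the pairing factors through $\Omega/\Omega[M]\cong M\Omega$. If $\mathcal S_0\subseteq\mathcal S$ is the annihilator of $\Omega$, we get
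\begin{equation}\label{count}
|\mathcal S|\leq|M\Omega|\cdot|\mathcal S_0|\leq|A\cap J|\cdot|\mathcal S_0|.
\end{equation}

It remains to bound $\mathcal S_0$. Let $\kappa\in\mathcal S_0$ and let $\phi$ be an element of the absolute Galois group of $L_n(\mu_M)$. By Chebotarev's theorem we can choose $\pi$ so that the Frobenius of a prime above it acts like $\phi$ on all the conjugates of $u$, $c$ and $\kappa$ modulo $M$. The primes of $L_n$ above $\pi$ are permuted simply transitively by $\GG_n$. So Lemma \ref{kolyvagin} gives
\begin{equation}\label{triple}
\sum_{g\in\GG_n}(gu)(\phi)\,(gc)(\phi)\,(g\kappa)(\phi)=0.
\end{equation}

As $\phi$ varies, the triples of functions in (\ref{triple}) form a subgroup of $\FF(u)\times\FF(c)\times\FF(\kappa)$. Conjugation by an automorphism over $L_n$ with cyclotomic character $t$ acts on the three factors by $t$, $t^{m-1}$ and $t^{1-m}$. Hence this subgroup contains $d$ times the whole product, where
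$$d=(t-t^{m-1})(t-t^{1-m})(t^{m-1}-t^{1-m}).$$
If $q=1$, take for $t$ a primitive root modulo $p$. Otherwise take $t=(1+q)^2$, which comes from the automorphism acting on $T$ as $1+q$. Since $m\geq3$, in both cases $d$ and $t^{1-m}-1$ divide $q^{Cm}$ in $\Z_p$.

Proposition \ref{detect} now applies to $d^3\gamma$ for every $\gamma\in\FF(\kappa)$. So $q^{Cm}\kappa$ becomes trivial over $L_n(\mu_M)$. It therefore lies in $H^1(\Gal(L_n(\mu_M)/L),\Z/M(1-m))$, which is killed by $t^{1-m}-1$ because the Galois group is abelian. Thus $\mathcal S_0$ is killed by $q^{Cm}$. Its $p$-rank is at most $Cp$, so $|\mathcal S_0|\leq q^{Cpm}$. Together with (\ref{pt}) and (\ref{count}), this proves the proposition.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
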